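\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[The porous medium equation without non-degeneracy]
{Short-time regularity for the porous medium equation without the
non-degeneracy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

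\begin{abstract}
We prove that the pressure of a compactly supported solution of the porous
medium equation stays smooth up to the free boundary for a positive time if it
is so initially. The result holds in every dimension and for every $m>1$. It
requires neither the usual non-degeneracy of the initial gradient nor any
regularity of the initial support. The time is bounded below in terms of the
Lipschitz constant of the initial velocity alone, and smoothness persists as
long as the Lipschitz constant of the velocity stays bounded. Near a boundary
point that does not move, the pressure is smooth during the entire waiting
time, although it may leave every Gevrey class at once.
\end{abstract}

\maketitle

\section{Introduction and notation}

We first fix the form of the equation. Let $n\geq1$, $m>1$ and $\kappa=m-1$.
The porous medium equation for a density $\rho\geq0$ with pressure
$v=\rho^\kappa$ is
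\[
  \partial_t\rho=\operatorname{div}(\rho\nabla v)=\frac{\kappa}{m}\,\Delta\rho^m .
\]
By a \emph{solution} we always mean the pressure $v$ of a continuous
nonnegative weak solution. We write $v_0=v(\cdot,0)$, $\Omega=\{v>0\}$ and
$\Omega_t=\{v(\cdot,t)>0\}$. In $\Omega\cap\{t>0\}$ the pressure is smooth and
satisfies
\begin{equation}\label{eq:pme}
  \cN(v):=\partial_tv-\kappa\, v\Delta v-|\nabla v|^2=0 .
\end{equation}
The gas moves with velocity $-\nabla v$, whose Lipschitz constant we denote by
\[
  L(t)=\sup_{x,y\in\Omega_t,\ x\neq y}
  \frac{|\nabla v(x,t)-\nabla v(y,t)|}{|x-y|}.
\]
A function is \emph{smooth up to the boundary} on a set if it agrees on that
set with a $C^\infty$ function of the ambient space.

We ask whether a pressure that is smooth up to the boundary on $\Omega_0$ keeps
this property for some time. One cannot expect it for all times, since second
derivatives may blow up \cite{Ar} and holes in the support may close
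\cite{AG}. The known short-time theorems assume the non-degeneracy condition
\begin{equation}\label{eq:nd}
  v_0+|\nabla v_0|\geq c>0\quad\text{on }\Omega_0,
\end{equation}
which goes back to Caffarelli, V\'azquez and Wolanski \cite{CVW}. It makes
$\partial\Omega_0$ a hypersurface, every point of which starts to move at once.
Under \eqref{eq:nd}, smoothness for small positive times was proved by
Daskalopoulos and Hamilton \cite{DH} and by Koch \cite{Ko}. Chau and Weinkove
\cite{ChW} obtained smoothness down to $t=0$ when $n=1$ or $m\leq2$, and Liu,
Wang and Zhou \cite{LWZ} recently lowered the regularity of the data to $C^1$.
For \emph{large} times, Kienzler, Koch and V\'azquez \cite{KKV} removed
\eqref{eq:nd}. As far as we know, the short-time question without
\eqref{eq:nd} has remained open. Simple cases are
\[
  v_0=(1-|x|^2)(1-|x|^2+x_1^2)\ \text{ on the unit ball},\qquad
  v_0=\prod_{i=1}^n(1-x_i^2)\ \text{ on the cube }(-1,1)^n,
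\]
with $n\geq2$. Here part of the boundary moves and part of it waits.

We answer the question with no condition on $\nabla v_0$ or on the shape of the
bounded set $\Omega_0$. There are constants $c$ and $C$, depending only on $n$
and $m$, such that
\begin{equation}\label{eq:intro}
  L(t)\leq C L(0)\qquad\text{for }0\leq t\leq c/L(0),
\end{equation}
and smoothness up to the boundary is preserved on this whole interval
(Theorem~\ref{th:main}). The support is carried by diffeomorphisms of $\R^n$,
so its corners, cusps and contact points persist. If smoothness is first lost
at a time $T^*$, then $L(t)\geq c/(T^*-t)$ (Corollary~\ref{cor:cont}). We also
prove a local result that is not restricted to short times: near a point of
$\partial\Omega_0$, smoothness lasts for as long as that point waits, whatever
singularities form elsewhere (Theorem~\ref{th:wait}). Two examples delimit
these statements. With a merely H\"older continuous initial velocity, the
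topology of the support can change at arbitrarily small times
(Remark~\ref{rem:holder}). Also, $C^\infty$ cannot be replaced by any Gevrey
class (Proposition~\ref{prop:gevrey}).

The proof starts by localizing to the length
$(t|f|+t^2|\nabla f|^2)^{1/2}$, where $f$ extends the initial pressure. The
idea of letting a function choose the scale at which it becomes non-degenerate
is that of Fefferman and Phong \cite{FP}. Under \eqref{eq:nd}, the resulting
boxes are the intrinsic cylinders of \cite{DH,Ko}. On each box that meets
$\Omega$ the solution is close to a traveling wave, with relative error $O(t)$,
and the flatness theorem of \cite{KKV} yields \eqref{eq:intro}. The bounds on
higher derivatives obtained in this way blow up as the boxes shrink. We overcome
this with (i) a consistency estimate, which provides a smooth function solving
\eqref{eq:pme} up to an error smaller than any power of the box size
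(Proposition~\ref{prop:cons}), and (ii) a stability estimate, which shows that
$v$ is equally close to this function (Proposition~\ref{prop:stab}).

Degenerate data have been studied before in special situations. If $v_0$ is
$C^2$ \emph{across} $\partial\Omega_0$, then $|\nabla v_0|^2\leq Cv_0$ and the
whole boundary waits. Bernstein's method for degenerate equations \cite{OR} is
then available; see \cite{Yu} for a Hessian bound of this kind. In one
dimension, Aronson, Caffarelli and Kamin \cite{ACK} described the leading
behavior at a waiting interface, while the smoothness theorems of
\cite{An,AV,HK} concern moving interfaces. For general data, Jacobs \cite{Ja}
constructed Lagrangian flows in a weak sense.

Let us recall the tools we need. We write $B_R=B(0,R)$. Solutions obey the
comparison principle on cylinders, and $\Omega_t$ increases with $t$. For
continuous compactly supported $v_0\not\equiv0$, the sets $\Omega_t$ of the
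Cauchy problem are bounded and exhaust $\R^n$. For $M,\varrho>0$, the change of
scale
\begin{equation}\label{eq:scaling}
  v\longmapsto (M\varrho^2)^{-1}v(\varrho x,t/M)
\end{equation}
preserves solutions. Set $\mu=n\kappa+2$ and $y=x-x_0$. The polynomial
$P=p_0(t)+p_1(t)\cdot y+\frac12p_2(t)|y|^2$ satisfies $\cN(P)=0$ if
\begin{equation}\label{eq:quad}
  p_2'=\mu p_2^2,\qquad p_1'=\mu p_2p_1,\qquad p_0'=n\kappa p_2p_0+|p_1|^2 .
\end{equation}
Its positive part $P_+$ is then a solution, namely a Barenblatt solution if
$p_2<0$ and its blow-up counterpart if $p_2>0$. For all of this see
\cite{DK,Va}. We use two deeper results.

\begin{proposition}[{\cite[Theorem 1]{KKV}}]\label{prop:kkv}
There is $\eps_0=\eps_0(n,m)>0$ such that, if $\eps\leq\eps_0$ and a solution
in $B_1\times(-1,0]$ satisfies $(x_n+t-\eps)_+\leq v\leq(x_n+t+\eps)_+$, then
$w=v-x_n-t$ satisfies
\[
  |\partial_t^i\partial_x^\alpha w|\leq C(n,m,i,\alpha)\,\eps
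  \quad\text{on }\Omega\cap\big(B_{1/2}\times[-\tfrac12,0]\big),
  \qquad i\geq0,\ |\alpha|\geq1 .
\]
\end{proposition}

The same bound follows for $\alpha=0$, because $|w|\leq\eps$ and
$\partial_tw=\kappa v\Delta w+2\partial_{x_n}w+|\nabla w|^2$ in $\Omega$. The
second result is a weak form of the intrinsic Harnack inequality.

\begin{proposition}[\cite{DB,DGV}]\label{prop:harnack}
There is $K_0=K_0(n,m)$ with the following property. Let $v(x,t)>0$, $R>0$ and
$\theta=K_0R^2/v(x,t)$. If $v$ is a solution in
$B(x,K_0R)\times(t-\theta,t+\theta)$, then $v(\cdot,t')>0$ on $B(x,R)$ for some
$t'\in(t,t+\theta)$.
\end{proposition}

Constants denoted by $C$ depend only on $n$, $m$ and any indicated parameters.
Constants denoted by $C'$ may also depend on the function $f$. The operators
$\nabla$, $\Delta$ and $D^2$ act on $x$, while $\partial^\gamma$ acts on
$(x,t)$.

Section~\ref{sec:c11} contains the local form of \eqref{eq:intro}. In
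Section~\ref{sec:smooth} we prove consistency and stability and deduce the main
theorem. Waiting points are treated in Section~\ref{sec:wait}. Two extension
lemmata are proved in Appendix~\ref{app}.

\section{A scale-invariant $C^{1,1}$ bound}\label{sec:c11}

We work in a normalized local setting. It involves a number
$T_0=T_0(n,m)\leq1/(48\mu)$, which will be decreased finitely many times in this
section and the next. The constants $C$ are not affected by these changes.

\begin{assumption}\label{ass}
We have $0<T\leq T_0$, and $v\leq1$ is a solution on $\ovl B_6\times[0,3T]$.
There is $f\in C^{1,1}(\ovl B_6)$ with $v_0=f$ on $\Omega_0$ and
\[
  |f|\leq1,\qquad|\nabla f|\leq1,\qquad\Lip(\nabla f)\leq1 .
\]
\end{assumption}

Since $v_0$ is continuous, $\Omega_0$ is a union of connected components of
$\{f>0\}$. In particular $v_0\leq f_+$. We introduce
\[
  \delta(x)=\big(|f|+|\nabla f|^2\big)^{1/2},\qquad
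  r(x,t)=\big(t|f|+t^2|\nabla f|^2\big)^{1/2},
\]
and the closed sets $Z=\{\delta=0\}$ and
$\Sigma=\{r=0\}=\{t=0\}\cup\{x\in Z\}$. For $0\leq t\leq1$ we have
$|\nabla r^2|\leq3t|\nabla f|\leq3r$ almost everywhere. Hence $r(\cdot,t)$ and
$\delta=r(\cdot,1)$ are Lipschitz with constant $3/2$. Moreover
\begin{equation}\label{eq:r}
  t\delta\leq r\leq t^{1/2}\delta,\qquad
  \theta\, r(x,t)\leq r(x,\theta t)\leq r(x,t)\quad(0\leq\theta\leq1).
\end{equation}
To a point $z$ we attach the affine solution of \eqref{eq:pme}
\[
  \ell_z(x,t)=f(z)+\nabla f(z)\cdot(x-z)+t|\nabla f(z)|^2 .
\]
Let $r_0=r(x_0,t_0)$. Taylor's formula and the inequality
$t_0|\nabla f(x_0)|\leq r_0$ give
\begin{equation}\label{eq:ell}
  |\ell_z-\ell_{x_0}|(x,t)\leq C_Ar_0^2\qquad\text{if }
  |z-x_0|\leq Ar_0,\quad|x-x_0|\leq2r_0,\quad0\leq t\leq2t_0 .
\end{equation}

\begin{theorem}\label{th:c11}
Under Assumption~\ref{ass} there is a function $F$ on $B_3\times[0,2T]$,
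continuous together with $\nabla F$, such that $F=v$ on $\Omega$, $F=f$ on
$\Sigma$, and the following hold.
\begin{enumerate}
\item[(i)] $\Lip(\nabla F(\cdot,t))\leq C$, $|F|\leq C\delta^2$ and
$|\nabla F|\leq C\delta$.
\item[(ii)] $F$ is smooth outside $\Sigma$.
\item[(iii)] At a point of $\partial\Omega\setminus\Sigma$ we have
$|\nabla f|\geq\frac23\delta>0$ and $|\nabla F-\nabla f|\leq\frac14|\nabla f|$.
Near such a point $\Omega=\{F>0\}$.
\end{enumerate}
\end{theorem}

The proof takes three lemmata. The first compares $v$ with a traveling wave.

\begin{lemma}\label{lem:sandwich}
Let $(x_0,t_0)\in\Omega$ with $x_0\in B_4$ and $t_0>0$. Then $r_0=r(x_0,t_0)>0$
and
\[
  (\ell_{x_0}-C_1r_0^2)_+\leq v\leq(\ell_{x_0}+C_1r_0^2)_+
  \qquad\text{for }|x-x_0|\leq2r_0,\quad0\leq t\leq t_0,
\]
where $C_1=C_1(n,m)$.
\end{lemma}

\begin{proof}
First let $z\in\Omega_0\cap B_5$. Let $P^\pm$ be the polynomials given by
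\eqref{eq:quad}, centered at $z$, with initial values
$\ell_z(x,0)\pm4|x-z|^2$. For $t\leq3T_0$ their coefficients satisfy
\[
  |p_2|\leq16,\qquad|p_1-\nabla f(z)|\leq Ct|\nabla f(z)|,\qquad
  |p_0-\ell_z(z,t)|\leq Cr(z,t)^2 .
\]
On the sphere $|x-z|=1$ we have $\pm P^\pm\geq2$ at $t=0$, hence
$\pm P^\pm\geq1$ for $t\leq3T_0$ if $T_0$ is small. At $t=0$ we have
$P^-\leq f\leq P^+$ on $B(z,1)$. The set $\{P^-(\cdot,0)>0\}$ is a ball that
contains $z$ and on which $f>0$, so it lies in $\Omega_0$. Therefore
$(P^-)_+\leq v_0\leq(P^+)_+$ at $t=0$. The comparison principle gives
\begin{equation}\label{eq:sandz}
  (\ell_z-E)_+\leq v\leq(\ell_z+E)_+\quad\text{for }|x-z|<1,
  \qquad E=C\big(|x-z|^2+r(z,t)^2\big).
\end{equation}
By continuity this holds for all $z\in\ovl\Omega_0\cap B_5$.

Next we estimate $d=\dist(x_0,\Omega_0)$. Suppose that $A\geq8$ and
$v_0\leq\frac12A|x-x_0|^2$ on $B(x_0,1)$. Comparison with
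$\frac12A(1-\mu At)^{-1}|x-x_0|^2$ shows that $v(x_0,t)=0$ while $\mu At<1$.
Hence $\mu At_0\geq1$. Since $8\mu t_0\leq\frac12$, the value $A=8$ is excluded,
and so $d<1$. Let $z\in\ovl\Omega_0\cap B_5$ be a point nearest to $x_0$. If
$d>0$, then $f(z)=0$, and every $x\in\Omega_0$ satisfies $|x-x_0|\geq d$ and
$|x-z|\leq2|x-x_0|$. Thus
\[
  v_0(x)\leq\big(2|\nabla f(z)|/d+2\big)|x-x_0|^2,
\]
and we may take $A=8+4|\nabla f(z)|/d$. We obtain
$d\leq8\mu t_0|\nabla f(z)|\leq\frac12|\nabla f(z)|$. It follows that
$|\nabla f(z)|\leq2|\nabla f(x_0)|$ and
\[
  |z-x_0|\leq16\mu t_0|\nabla f(x_0)|\leq16\mu r_0 .
\]
This is also true if $d=0$. In the region of the statement we now have
$|x-z|+r(z,t)\leq Cr_0<1$, if $T_0$ is small. The inequalities follow from
\eqref{eq:sandz} and \eqref{eq:ell}. If $r_0$ were zero, they would give
$v(x_0,t_0)=0$.
\end{proof}

For $t>0$ we set
\[
  \lambda(x,t)=\ell_x(x,t)=f+t|\nabla f|^2,\qquad
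  h(x,t)=r^2/t=|f|+t|\nabla f|^2 .
\]
We require $3C_1T_0\leq1/100$. The lemma then gives
\begin{equation}\label{eq:vlambda}
  |v-\lambda|\leq h/100\qquad\text{on }\ovl\Omega\cap(B_4\times(0,3T]).
\end{equation}
If $|\lambda|\leq h/10$, then $h\leq h/10+2t|\nabla f|^2$, that is,
$t|\nabla f|^2\geq9h/20$. Therefore
\begin{equation}\label{eq:front}
  |\lambda|\leq h/10\quad\Longrightarrow\quad
  \tfrac23r\leq t|\nabla f|\leq r\quad\text{and}\quad
  |\lambda|\leq\tfrac29t|\nabla f|^2 .
\end{equation}
By \eqref{eq:vlambda}, this applies at the points of
$\partial\Omega\setminus\Sigma$ with $x\in B_4$.

\begin{lemma}\label{lem:der}
With the notation of Lemma~\ref{lem:sandwich}, we have for all $i$ and $\alpha$
\[
  |\partial_t^i\partial_x^\alpha(v-\ell_{x_0})(x_0,t_0)|
  \leq C_{i\alpha}\,t_0^{-i}r_0^{2-|\alpha|}.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_{x_0}$ and $b=\nabla f(x_0)$, and evaluate $\lambda$ and $h$ at
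$(x_0,t_0)$. By \eqref{eq:vlambda} we have $\lambda>-h/10$, so there are two
cases.

Suppose that $\lambda\geq h/10$. We use the variables $x=x_0+r_0y$,
$t=t_0(1+\tau)$ and set $\tilde v=v/h$, $\tilde\ell=\ell/h$. Then $\tilde v$ is
a solution, and $|\nabla\tilde\ell|$ and $|\partial_\tau\tilde\ell|$ are at most
$1$. On the cylinder $|y|\leq1/100$, $-1/100\leq\tau\leq0$,
Lemma~\ref{lem:sandwich} gives $1/20\leq\tilde v\leq2$. The equation is thus
uniformly parabolic there, and all derivatives of $\tilde v$ are bounded on a
smaller cylinder by the interior estimates of \cite{LSU}. The difference
$w=\tilde v-\tilde\ell$ satisfies
\[
  \partial_\tau w=\kappa\tilde v\Delta w+\nabla(\tilde v+\tilde\ell)\cdot\nabla w,
  \qquad|w|\leq C_1t_0 .
\]
By linear interior estimates, each derivative of $w$ at the origin is $O(t_0)$.
Since $ht_0=r_0^2$, this is the claim.

Suppose now that $|\lambda|\leq h/10$. Set $R=t_0|b|$ and
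$x_*=x_0-\lambda b/|b|^2$. By \eqref{eq:front} we have
$\frac23r_0\leq R\leq r_0$ and $|x_*-x_0|\leq\frac29R$. After a rotation
$b=|b|e_n$. In the variables $x=x_*+Ry$, $t=t_0(1+\tau)$, the function
$t_0R^{-2}v$ is a solution and $t_0R^{-2}\ell=y_n+\tau$. By
Lemma~\ref{lem:sandwich}, Proposition~\ref{prop:kkv} applies with
$\eps=\frac94C_1t_0$ if $T_0$ is small. The point $(x_0,t_0)$ corresponds to
$|y|\leq\frac29$, $\tau=0$. Scaling back gives the claim.
\end{proof}

For $(x_0,t_0)\notin\Sigma$ we define the boxes
\[
  Q_\eps(x_0,t_0)=\{|x-x_0|<\eps\, r(x_0,t_0),\ |t-t_0|<\eps t_0\}.
\]
On $Q_{1/4}(x_0,t_0)$, each of $t$, $r$ and $\delta$ stays within a factor $3$
of its value at the center. We can therefore use the covering argument for
slowly varying metrics \cite[Section 1.4]{Ho}. Choose a maximal family of points
$(x_j,t_j)$ in $\mathcal O=(B_3\times[0,2T])\setminus\Sigma$ whose boxes
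$Q_{1/100}$ are disjoint, and set
\[
  r_j=r(x_j,t_j),\qquad Q_j=Q_{1/8}(x_j,t_j),\qquad
  Q_j^*=Q_{1/4}(x_j,t_j)\subset B_4\times(0,3T).
\]
The boxes $Q_{1/16}(x_j,t_j)$ cover $\mathcal O$ by maximality. By a comparison
of volumes, the $Q_j^*$ have bounded overlap and are locally finite outside
$\Sigma$. For a function $u$ on an open subset of $Q_j^*$ we put
\[
  \|u\|_{k,j}=\max_{i+|\alpha|\leq k}\ \sup\,
  t_j^{\,i}\,r_j^{|\alpha|}\,|\partial_t^i\partial_x^\alpha u| .
\]
There are $\varphi_j\in C_c^\infty(Q_j)$ with $\|\varphi_j\|_{k,j}\leq C_k$ and
$\sum_j\varphi_j=1$ in a neighborhood of $\mathcal O$.

\begin{lemma}\label{lem:ext}
For each $j$ there is a linear operator $E_j$ with the following property. If
$u$ is smooth on $\Omega\cap Q_j^*$ with bounded derivatives of all orders, then
$E_ju\in C^\infty(Q_j)$, $E_ju=u$ on $\Omega\cap Q_j$, and
$\|E_ju\|_{k,j}\leq C_k\|u\|_{k,j}$ for every $k\geq0$.
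\end{lemma}

This lemma is proved in Appendix~\ref{app}. We can now assemble the local
estimates.

\begin{proof}[\bfseries Proof of Theorem~\ref{th:c11}]
We set $F=f$ on $\Sigma$ and
\[
  F=\sum_j\varphi_j\big(\ell_{x_j}+E_j(v-\ell_{x_j})\big)\quad\text{on }\mathcal O .
\]
Then $F=v$ on $\Omega$, and (ii) holds. If $(z,t)\in Q_j^*$, the affine function
$\ell_z-\ell_{x_j}$ satisfies $\|\ell_z-\ell_{x_j}\|_{k,j}\leq Cr_j^2$ by
\eqref{eq:ell}. With Lemma~\ref{lem:der} this gives
\begin{equation}\label{eq:vbox}
  \|v-\ell_{x_j}\|_{k,j}\leq C_kr_j^2\qquad\text{on }\Omega\cap Q_j^* .
\end{equation}
Lemma~\ref{lem:ext} now yields
$|\partial_x^\alpha(F-\ell_z)(z,t)|\leq C_\alpha r(z,t)^{2-|\alpha|}$ on
$\mathcal O$. In particular,
\begin{equation}\label{eq:F}
  |F-f|\leq Ct\delta^2,\qquad|\nabla F-\nabla f|\leq Cr,\qquad|D^2F|\leq C
  \qquad\text{on }\mathcal O .
\end{equation}
As $\delta\leq\frac32\dist(\cdot,Z)$, the gradient of $F-f$ exists and vanishes
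on $\Sigma$, and both $F$ and $\nabla F$ are continuous. For fixed $t$, the
continuous function $\nabla(F-f)$ vanishes on $Z$ and is locally Lipschitz with
constant $C$ outside $Z$. It is therefore Lipschitz with constant $C$ on $B_3$.
This proves (i).

At a point of $\partial\Omega\setminus\Sigma$, \eqref{eq:front} and
\eqref{eq:r} give $|\nabla f|\geq2r/(3t)\geq\frac23\delta$. By \eqref{eq:F} we
then have $|\nabla F-\nabla f|\leq CT_0|\nabla f|\leq\frac14|\nabla f|$. Since
$F=0$ and $\nabla F\neq0$ there, the point has a neighborhood in which
$\{F>0\}$ is connected. In that neighborhood $\Omega$ is a nonempty open subset
of $\{F>0\}$. It is also relatively closed, because $F=v$ on $\ovl\Omega$. This
proves (iii).
\end{proof}

\section{Smooth initial pressures: consistency and stability}\label{sec:smooth}

Until Theorem~\ref{th:main} we keep Assumption~\ref{ass} and suppose in addition
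that $f\in C^\infty(\ovl B_6)$. The number $T_0$ still depends only on $n$ and
$m$. Our small parameter is
\[
  \omega(x,t)=t\,\delta(x).
\]
It is Lipschitz, vanishes exactly on $\Sigma$, and satisfies
$\omega\leq\min(1,r,2t)$. If $f$ has zeros of infinite order, $\omega$ can be
smaller than any power of the distance to $\Sigma$. A Taylor expansion along
$\Sigma$ would then be too crude. We expand in powers of $f$ and $\nabla f$
instead.

\subsection{Consistency estimate}

\begin{proposition}\label{prop:cons}
There is $\Phi\in C^\infty(\ovl B_4\times[0,3T_0])$ with $\Phi=f$ on $\Sigma$
and
\begin{align}
  |\cN(\Phi)|&\leq C'_N\,\omega^N\qquad\text{for every }N,\label{eq:cons}\\
  |\nabla\Phi-\nabla f|&\leq Ct|\nabla f|+C't\delta^2.\label{eq:gradPhi}
\end{align}
\end{proposition}

\begin{proof}
Let $\cP_k$ be the space of polynomials in $(s,\eta)\in\R\times\R^n$ of the form
\[
  a=\sum_{2i+|\alpha|=k}c_{i\alpha}(x,t)\,s^i\eta^\alpha,\qquad
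  c_{i\alpha}\in C^\infty(\ovl B_4\times[0,3T_0]).
\]
We denote by $\widehat a(x,t)$ the value of $a$ at $s=f(x)$, $\eta=\nabla f(x)$,
so that $\widehat a=O(\delta^k)$. The chain rule reads
$\partial_{x_l}\widehat a=\widehat{D_la}$, where
\[
  D_l=\partial_{x_l}+Y_l,\qquad
  Y_l=\eta_l\partial_s+\sum_{i=1}^n(\partial_{x_l}\partial_{x_i}f)\,\partial_{\eta_i}.
\]
Here $\partial_{x_l}$ preserves $\cP_k$, and $Y_l$ maps $\cP_k$ to $\cP_{k-1}$.
For $a\in\cP_i$ and $b\in\cP_j$ we can thus write
\[
  \sum_l\big(\kappa\,aD_l^2b+D_la\,D_lb\big)=\sum_{\nu=0}^2\cB_\nu(a,b),
  \qquad\cB_\nu(a,b)\in\cP_{i+j+\nu-2}.
\]
The leading part $\cB_0(a,b)=\sum_l(\kappa\,aY_l^2b+Y_la\,Y_lb)$ contains no
$x$-derivative of the coefficients of $a$ and $b$.

We define $a_k\in\cP_k$, $k\geq2$, by
\begin{equation}\label{eq:hier}
  \partial_ta_k=\sum_{i+j+\nu=k+2}\cB_\nu(a_i,a_j),\qquad
  a_2|_{t=0}=s,\qquad a_k|_{t=0}=0\quad(k\geq3).
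\end{equation}
For $k=2$ this is $\partial_ta_2=\cB_0(a_2,a_2)$, a quadratic system of ordinary
differential equations in which $x$ enters only through $D^2f(x)$. Since
$|D^2f|\leq1$, its solution exists on $[0,3T_0]$ for a small $T_0(n,m)$. It is
smooth in $(x,t)$, and the coefficients of $a_2-s$ are bounded by $Ct$. For
$k\geq3$, the unknown $a_k$ occurs on the right only in
$\cB_0(a_2,a_k)+\cB_0(a_k,a_2)$. The system is then linear, and it has a smooth
solution on the same interval.

The coefficients of $a_k$ vanish at $t=0$ to order at least $k/2-1$. Indeed, by
induction the source terms in \eqref{eq:hier} vanish to order at least
$(i+j)/2-2\geq k/2-2$. Consequently
\begin{equation}\label{eq:ak}
  |\partial^\gamma\widehat a_k|\leq C'_k\,\omega^{k/2-1-|\gamma|}
  \qquad\text{for }|\gamma|\leq k/2-1 .
\end{equation}
Let $\Phi_K=\widehat a_2+\dots+\widehat a_K$ with $K\geq3$. Then $-\cN(\Phi_K)$
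is the sum of the values of the $\cB_\nu(a_i,a_j)$ with $i,j\leq K$ and
$i+j+\nu>K+2$. In these terms $i+j\geq K+1$, so
\begin{equation}\label{eq:resK}
  |\cN(\Phi_K)|\leq C'_K\,\omega^{(K-3)/2}.
\end{equation}

We sum the series by Borel's method. The smooth function
$q=t(f^2+|\nabla f|^2)$ satisfies $\frac12\omega^4\leq q\leq2\omega$. Let
$\chi\in C_c^\infty((-1,1))$ equal $1$ near $0$. Then
$|\partial^\gamma\chi(q/\eps)|\leq C'_\gamma\omega^{-4|\gamma|}$ uniformly in
$\eps\in(0,1]$. For $k\geq20$ and $|\gamma|\leq k/20$, \eqref{eq:ak} gives
$|\partial^\gamma(\chi(q/\eps)\widehat a_k)|\leq C'_k\omega^{k/4}$. On the
support of this function $\omega^4\leq2\eps$, so we can choose $\eps_k$ such
that
\[
  |\partial^\gamma(\chi(q/\eps_k)\widehat a_k)|\leq2^{-k}\omega^{k/5}
  \qquad\text{for }|\gamma|\leq k/20 .
\]
The series $\Phi=\Phi_{19}+\sum_{k\geq20}\chi(q/\eps_k)\widehat a_k$ then
converges in $C^\infty$, and $\Phi=f$ on $\Sigma$. Fix $K\geq40$. Where $\omega$
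is small enough, the cutoffs with $k\leq K$ equal $1$. Hence the derivatives of
$\Phi-\Phi_K$ of order at most two are $O(\omega^{K/5})$. Together with
\eqref{eq:resK}, this proves \eqref{eq:cons}.

Finally, $Y_la_2-\eta_l$ is linear in $\eta$ with coefficients bounded by $Ct$.
This gives the first term in \eqref{eq:gradPhi}. All other terms in
$\nabla\Phi_{19}$ come from spaces $\cP_k$ with $k\geq2$ and have coefficients
that vanish at $t=0$. They are therefore $O(t\delta^2)$, and so is
$\nabla(\Phi-\Phi_{19})=O(\omega^4)$.
\end{proof}

\subsection{Stability}

We apply the maximum principle on $\ovl\Omega$. As in Fichera's theory, no
condition is needed on the free boundary; compare \cite{ChW,DH,OR}.

\begin{proposition}\label{prop:stab}
For every $N$ we have $|v-\Phi|\leq C'_N\,\omega^N$ on
$\Omega\cap(B_2\times[0,2T])$.
\end{proposition}

\begin{proof}
Let $F$ be given by Theorem~\ref{th:c11}. The function $u=F-\Phi$ is bounded and
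continuous, and it vanishes on $\Sigma$. On $\ovl\Omega\setminus\Sigma$ we have
$\cN(F)=0$, hence
\[
  \cL u=-\cN(\Phi),\qquad
  \cL=\partial_t-\kappa F\Delta-\nabla(F+\Phi)\cdot\nabla-\kappa(\Delta\Phi).
\]
On $\partial\Omega\setminus\Sigma$, Theorem~\ref{th:c11}\,(iii) and
\eqref{eq:gradPhi} give $|\nabla\Phi-\nabla f|\leq(CT_0+C'\omega)|\nabla f|$. We
take $T_0$ so small that $CT_0\leq\frac18$. There is then $\omega_0>0$,
depending on $f$, such that
\begin{equation}\label{eq:inward}
  \nabla\Phi\cdot\nabla F>0\qquad\text{on }\partial\Omega\cap\{0<\omega<\omega_0\}.
\end{equation}

Fix $N\geq2$ and $x_0\in B_2\setminus Z$, and write $\delta_0=\delta(x_0)$ and
$y=x-x_0$. On the cylinder $\{|y|\leq1\}\times[0,2T]$ we consider
\[
  W=Ke^{\Lambda t}\sigma^N,\qquad\sigma=|y|^2+\Lambda t\delta_0^2,\qquad
  K,\Lambda\geq1 .
\]
For $t>0$ we have
\[
  \partial_tW\geq\Lambda(1+\delta_0^2/\sigma)W,\qquad
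  |\nabla W|\leq2N|y|W/\sigma,\qquad|\Delta W|\leq C_NW/\sigma .
\]
Moreover $|F|+|\nabla F|^2+|\nabla\Phi|^2\leq C'\delta^2\leq
C'(\delta_0^2+|y|^2)$. It follows that
\[
  \cL W\geq(\Lambda-C'_N)(1+\delta_0^2/\sigma)W,
\]
where $C'_N$ does not depend on $x_0$, $K$ or $\Lambda$. We fix $\Lambda$ so that
$\cL W\geq W$. Since $\omega^2\leq C\sigma$, \eqref{eq:cons} allows us to fix
$K$, independently of $x_0$, such that $W\geq|\cN(\Phi)|$ on the cylinder and
$W\geq|u|$ wherever $|y|=1$ or $\omega\geq\omega_0$.

For either sign, $\psi=\pm u-W$ now satisfies $\cL\psi\leq0$ on
$\ovl\Omega\setminus\Sigma$. Let $\Lambda_0>\kappa\sup|\Delta\Phi|$. Suppose that
$e^{-\Lambda_0t}\psi$ has a positive maximum on the intersection of
$\ovl\Omega$ with the cylinder. At a maximum point, $|y|<1$ and
$0<\omega<\omega_0$.

If this point lies in $\Omega$, then $\partial_t\psi\geq\Lambda_0\psi$,
$\nabla\psi=0$ and $\Delta\psi\leq0$. If it lies on $\partial\Omega$, then
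$\partial\Omega$ is locally the smooth hypersurface $\{F=0\}$, on which
$\partial_tF=|\nabla F|^2$. The field $\partial_t-\nabla F\cdot\nabla$ is thus
tangent to $\partial\Omega$. Following it backward in time gives
$(\partial_t-\nabla F\cdot\nabla)\psi\geq\Lambda_0\psi$. By \eqref{eq:inward},
the vector $\nabla\Phi$ points into $\Omega_t$, so
$\nabla\Phi\cdot\nabla\psi\leq0$. Also $F\Delta\psi=0$. In both cases
$\cL\psi\geq(\Lambda_0-\kappa\Delta\Phi)\psi>0$, which is a contradiction.

Hence $|u|\leq W$ on $\Omega$. At $x=x_0$ this gives
$|u|\leq C'_N(t\delta_0^2)^N\leq C'_N\omega^N$. By Lemma~\ref{lem:sandwich},
$\Omega$ has no points with $x\in Z$, so the proof is complete.
\end{proof}

\subsection{Regularity theorem}

We first state the local result.

\begin{theorem}\label{th:local}
Under Assumption~\ref{ass}, with $f$ smooth, there is
$G\in C^\infty(B_1\times[0,T])$ such that $G=v$ on $\Omega$. On $\Sigma$ we have
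$G=f$ and $\nabla G=\nabla f$, and $\cN(G)$ vanishes to infinite order.
\end{theorem}

\begin{proof}
If $Q_j$ meets $B_1\times[0,T]$, then $Q_j^*\subset B_2\times(0,2T)$. For such
$j$ set $w_j=\varphi_jE_j(v-\Phi)$ and $\omega_j=\omega(x_j,t_j)$. By
Lemma~\ref{lem:ext}, Proposition~\ref{prop:stab} and \eqref{eq:vbox},
\[
  \|w_j\|_{0,j}\leq C'_N\,\omega_j^N,\qquad\|w_j\|_{k,j}\leq C'_k .
\]
The interpolation inequality
$\|w_j\|_{k,j}^2\leq C_k\|w_j\|_{0,j}\|w_j\|_{2k,j}$ gives
$\|w_j\|_{k,j}\leq C'_{kN}\omega_j^N$ for all $k$ and $N$. Now
$r_j\geq\omega_j$ and $2t_j\geq\omega_j$, and the boxes have bounded overlap. So
every derivative of $w=\sum_jw_j$ is $O(\omega^N)$ for every $N$. As
$\omega\leq C\dist(\cdot,\Sigma)$, the extension of $w$ by zero is smooth and
vanishes to infinite order on $\Sigma$. We take $G=\Phi+w$. The last assertions
follow from Proposition~\ref{prop:cons}.
\end{proof}

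We come to the main result.

\begin{theorem}\label{th:main}
Let $n\geq1$ and $m>1$. There are $c,C>0$, depending only on $n$ and $m$, with
the following property. Let $v$ be the solution in $\R^n\times[0,\infty)$ with a
continuous compactly supported initial pressure $v_0\not\equiv0$. Assume that
$v_0\in C^1(\Omega_0)$ and $L(0)<\infty$, and set $T=c/L(0)$.
\begin{enumerate}
\item[(i)] We have $L(t)\leq CL(0)$ for $0\leq t\leq T$.
\item[(ii)] The flow of $-\nabla v$ extends to a continuous family
$(X_t)_{0\leq t\leq T}$ of bi-Lipschitz homeomorphisms of $\R^n$ with
$X_0=\mathrm{id}$ and $X_t(\Omega_0)=\Omega_t$. For $0<t\leq T$,
$\partial\Omega_t$ is a smooth hypersurface outside the fixed set
$\{x\in\partial\Omega_0:\nabla v_0(x)=0\}$, where the gradient is the limit from
$\Omega_0$.
\item[(iii)] If $v_0$ is smooth up to the boundary on $\Omega_0$, then $v$ is
smooth up to the boundary on $\Omega\cap\{0\leq t\leq T\}$, and $(X_t)$ can be
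taken to be a smooth family of diffeomorphisms.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:whitney}, $v_0|_{\Omega_0}$ has an extension $f$ to $\R^n$ with
$\Lip(\nabla f)\leq M_0:=CL(0)$, and $f$ is smooth in case (iii). We apply
\eqref{eq:scaling} to $v$ and $f$ with $M=19M_0$. If $\varrho$ is large, the
rescaled functions satisfy Assumption~\ref{ass} with $T_0$ in place of $T$, and
the rescaled solution is supported in $B_{1/4}$ for $t\leq3T_0$. It suffices to
prove the assertions for this solution on $[0,T_0]$.

We multiply the function $F$ of Theorem~\ref{th:c11} by a fixed function in
$C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. This gives an extension of
$v|_\Omega$ to $\R^n\times[0,T_0]$, still denoted by $F$, with
$\Lip(\nabla F(\cdot,t))\leq C$. Scaling back proves (i).

Let $X_t$ be the flow of $-\nabla F$. While a trajectory is in
$\Omega\cap\{t>0\}$, equation \eqref{eq:pme} gives
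\[
  \frac{d}{dt}\,v(X_t(x),t)=\kappa\,(v\Delta v)(X_t(x),t),\qquad|\Delta v|\leq C.
\]
Along each trajectory, $v$ is therefore either always positive or always zero.
Hence $X_t(\Omega_0)=\Omega_t$. Let $x\in\partial\Omega_t$ with $t>0$. If
$x\notin Z$, then $\partial\Omega_t$ is smooth near $x$ by
Theorem~\ref{th:c11}\,(iii). If $x\in Z$, then $x$ is fixed by the flow, so
$x\in\partial\Omega_0$ and $\nabla v_0(x)=\nabla f(x)=0$. This proves (ii). For
(iii) we use the function $G$ of Theorem~\ref{th:local} in place of $F$.
\end{proof}

Since $T$ does not depend on higher derivatives of $v_0$, we obtain a
continuation criterion.

\begin{corollary}\label{cor:cont}
Let $v_0$ be as in Theorem~\ref{th:main}\,{\rm(iii)}. Let $T^*$ be the supremum
of the times $\tau$ such that $v$ is smooth up to the boundary on
$\Omega\cap\{t\leq\tau\}$. If $T^*<\infty$, then
\[
  L(t)\geq\frac{c}{T^*-t}\qquad\text{for }0\leq t<T^* .
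\]
\end{corollary}

\begin{proof}
Let $t<t'<T^*$. There is a smooth extension of $v|_\Omega$ on $[0,t']$.
Theorem~\ref{th:main}, applied from time $t$, gives another on $[t,t+c/L(t)]$.
We join them by a partition of unity in time and find $T^*\geq t+c/L(t)$.
\end{proof}

\begin{remark}\label{rem:holder}
The Lipschitz condition on $\nabla v_0$ cannot be weakened to a H\"older
condition. Let $0\leq\phi\in C_c^\infty(B_1)$ vanish at $0$ and be positive on
$\partial B_{1/2}$. The solution with initial pressure $\phi$ is positive on
$\ovl B_{1/2}$ at some time $t_1$. Set $z_j=2^{2-j}e_1$ and
\[
  v_0(x)=\sum_{j\geq1}j\,4^{-j}\phi\big(2^j(x-z_j)\big).
\]
Then $v_0\in C^{1,\beta}(\R^n)$ for every $\beta<1$. By scaling and comparison,
$v$ is positive on $B(z_j,2^{-j-1})$ at time $t_1/j$. It is positive on the
boundary of this ball at all times. If $(X_t)$ were a continuous family of
homeomorphisms with $X_0=\mathrm{id}$ and $X_t(\Omega_0)=\Omega_t$, the path
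$X_t(z_j)$ would stay in $\{v=0\}$ and could not leave the ball. So no such
family exists on any interval $[0,T]$. The same argument for a single term of
the sum shows that the time $c/L(0)$ is optimal up to the value of $c$.
\end{remark}

\section{Smoothness at a waiting point}\label{sec:wait}

\subsection{Setting}

Let $v$ be a solution in $B_{\varrho_0}\times[0,T_1)$ with
$0\in\partial\Omega_0$. We assume that, near $0$, $v_0$ agrees on $\Omega_0$ with
a smooth function $f$. Then $f(0)=0$. If $\nabla f(0)\neq0$, then
\eqref{eq:sandz}, after a change of scale, shows that $v(0,t)>0$ for $t>0$. We
therefore assume that $\nabla f(0)=0$, and we define the waiting time
\[
  t_*=\sup\{t\in[0,T_1):v(0,t)=0\}.
\]
No hypothesis is made on $v$ away from the origin. The following growth bound is
classical; we include the proof.

\begin{lemma}\label{lem:growth}
We have $t_*>0$. For each $T'<t_*$ there are $A,\varrho>0$ such that
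$v\leq A|x|^2$ on $B_\varrho\times[0,T']$.
\end{lemma}

\begin{proof}
On a small ball we compare $v$ with $\frac12A_0(1-\mu A_0t)^{-1}|x|^2$, where
$A_0$ is large. This gives $v\leq A_0|x|^2$ there for $t\leq t_1$, with some
$t_1>0$. Suppose now that $v(x,t)>A|x|^2$, where $0<|x|<\varrho$ and
$t_1\leq t\leq T'$. We apply Proposition~\ref{prop:harnack} with $R=2|x|$, so
that $\theta\leq4K_0/A$. If $A$ is large and $\varrho$ is small, the cylinder in
that proposition lies in $B_{\varrho_0}\times(0,t_*)$. We obtain $v(0,t')>0$ for
some $t'<t_*$, which is impossible.
\end{proof}

\subsection{A bound for the Hessian}

Let $U$ be a neighborhood of $0$ and $I$ a compact interval. We call
$G\in C^\infty(U\times I)$ \emph{admissible on $I$} if $G=v$ on $\Omega$, if $G$
and $\nabla G$ vanish on $\{0\}\times I$, and if $\cN(G)$ vanishes there to
infinite order. Let $G_k$ be the part of degree $k$ in the Taylor series of
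$G(\cdot,t)$ at $0$. For an admissible function,
\begin{equation}\label{eq:taylor}
  \partial_tG_k=\sum_{\substack{i+j=k+2\\ i,j\geq2}}
  \big(\kappa\,G_i\Delta G_j+\nabla G_i\cdot\nabla G_j\big),\qquad k\geq2 .
\end{equation}
This is a triangular system of ordinary differential equations. The Taylor
series at one time thus determines it on all of $I$. In particular
$H(t)=D^2G(0,t)$ satisfies
\begin{equation}\label{eq:riccati}
  H'=\kappa(\tr H)H+2H^2 .
\end{equation}

\begin{lemma}\label{lem:hess}
Let $T'$ and $A$ be as in Lemma~\ref{lem:growth}. If $G$ is admissible on
$[0,\tau]\subset[0,T']$ and $G(\cdot,0)=f$, then
\[
  |H(t)|\leq A':=e^{2\mu AT'}|D^2f(0)|\qquad\text{for }0\leq t\leq\tau .
\]
\end{lemma}

\begin{proof}
We first show that the eigenvalues of $H(t)$ are at most $2A$. Otherwise there
are a unit vector $e$ and $A_1>A$ such that $\partial_e^2G(\cdot,t)\geq2A_1$ near
$0$. Since $0\in\ovl\Omega_0\subset\ovl\Omega_t$, there are points
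$z_k\in\Omega_t$ tending to $0$. After passing to a subsequence and possibly
changing the sign of $e$, we have $\partial_eG(z_k,t)\geq0$. Then
$G(z_k+se,t)>A_1s^2$ for $0\leq s\leq s_0$, with a small fixed $s_0$. As
$G(\cdot,t)$ vanishes on $\partial\Omega_t$, this segment lies in $\Omega_t$.
Hence $A_1s_0^2\leq A|z_k+s_0e|^2$, which is false for large $k$.

By uniqueness for \eqref{eq:riccati}, $H(t)$ is diagonal in any orthonormal basis
that diagonalizes $H(0)$. Its entries satisfy $H_{ii}'=(\kappa\tr
H+2H_{ii})H_{ii}$, and the factor in parentheses is at most $2\mu A$. The claim
follows.
\end{proof}

\subsection{Regularity theorem and loss of analyticity}

Lemma~\ref{lem:hess} lets us apply Theorem~\ref{th:local} repeatedly with a
fixed time step.

\begin{theorem}\label{th:wait}
In the setting above, for every $T<t_*$ there is a neighborhood $U$ of $0$ such
that $v$ is smooth up to the boundary on $\Omega\cap(U\times[0,T])$. More
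precisely, there is a function $G$, admissible on $[0,T]$, with $G(\cdot,0)=f$.
Its Taylor series at $0$ is determined by that of $f$ through
\eqref{eq:taylor}.
\end{theorem}

\begin{proof}
Choose $T'\in(T,t_*)$, take $A$ and $A'$ from the two lemmata, and set
\[
  M=36(A+A'+1),\qquad\theta=\min\big(T_0/M,\ (T'-T)/3\big).
\]
Let $0\leq\tau\leq T$. Let $g$ be smooth near $0$ and equal to $v(\cdot,\tau)$ on
$\Omega_\tau$, with $g(0)=0$, $\nabla g(0)=0$ and $|D^2g(0)|\leq A'$. If
$\varrho$ is small, the functions
\[
  (M\varrho^2)^{-1}v(\varrho x,\tau+t/M)\qquad\text{and}\qquad
  (M\varrho^2)^{-1}g(\varrho x)
\]
satisfy Assumption~\ref{ass} with $M\theta$ in place of $T$, and $0\in Z$. By
Theorem~\ref{th:local} there is a function admissible on $[\tau,\tau+\theta]$
with initial value $g$.

Taking $\tau=0$ and $g=f$ gives a function admissible on $[0,\theta]$. Suppose
next that $G$ is admissible on $[0,\tau+\theta/2]$, with $\tau\leq T$ and
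$G(\cdot,0)=f$. By Lemma~\ref{lem:hess} we may take $g=G(\cdot,\tau)$, and we
obtain $\tilde G$ admissible on $[\tau,\tau+\theta]$. By \eqref{eq:taylor},
$G-\tilde G$ vanishes to infinite order on $\{0\}\times[\tau,\tau+\theta/2]$. A
partition of unity in time therefore joins $G$ and $\tilde G$ into a function
admissible on $[0,\tau+\theta]$. Each step gains $\theta/2$, so we reach $T$ after
finitely many steps.
\end{proof}

A non-degenerate moving free boundary is analytic \cite{An,Ko}. At a waiting
point the behavior of the pressure is quite different.

\begin{proposition}\label{prop:gevrey}
Suppose that $v_0=x_1^2+x_1^3$ near $0$. For $0<t<t_*$, the function $v(\cdot,t)$
is $C^\infty$ near $0$, but it belongs to no Gevrey class in any neighborhood of
$0$.
\end{proposition}

\begin{proof}
Near $0$ the set $\Omega_t\supset\Omega_0$ is dense, so $v$ coincides with the
function $G$ of Theorem~\ref{th:wait}. By uniqueness for \eqref{eq:taylor} we have
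$G_k=g_k(t)x_1^k$, where
\[
  g_k'=\sum_{\substack{i+j=k+2\\ i,j\geq2}}\big(\kappa j(j-1)+ij\big)g_ig_j,
  \qquad g_2(0)=g_3(0)=1,\qquad g_k(0)=0\quad(k\geq4).
\]
By induction all $g_k$ are nonnegative, and so $g_2,g_3\geq1$. Let $k\geq4$. The
terms $(i,j)=(3,k-1)$ and $(2,k)$ give $g_k'\geq g_{k-1}$ and
$g_k'\geq\kappa k(k-1)g_k$. Using the first inequality on $[0,t/2]$ and the second
on $[t/2,t]$, we find
\[
  g_k(t)\geq\frac{(t/2)^{k-3}}{(k-3)!}\,e^{\kappa k(k-1)t/2}.
\]
For any $R$ and $s$, this exceeds $R^k(k!)^s$ when $k$ is large.
\end{proof}

\appendix
\section{Extension results}\label{app}

\subsection{Proof of Lemma~\ref{lem:ext}}

If $Q_j^*\subset\Omega$, we let $E_j$ be the restriction to $Q_j$. If
$Q_j^*\cap\Omega=\emptyset$, we set $E_j=0$. Otherwise $Q_j^*$ contains a point
$(x',t')\in\partial\Omega$. Set $b=\nabla f(x')$. By \eqref{eq:front}, $t_j|b|$ is
comparable to $r_j$. On $\Omega\cap Q_j^*$, Lemma~\ref{lem:der} then gives
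\[
  |\nabla v-b|\leq Cr_j\leq CT_0|b|\leq\tfrac12|b|,\qquad
  |\partial_tv|\leq C|b|^2,
\]
if $T_0$ is small.

We pass to the coordinates $((x-x_j)/r_j,(t-t_j)/t_j)$. In these, $Q_j$ and
$Q_j^*$ are fixed convex cylinders $Q$ and $Q^*$, and $\|\cdot\|_{k,j}$ is the
$C^k$ norm. On $\Omega\cap Q^*$, the derivative of $v$ in the direction
$e=(b/|b|,0)$ is at least $\frac12r_j|b|$, while the space-time gradient of $v$ has
length at most $Cr_j|b|$. Thus $v$ increases there along all directions of an open
convex circular cone $\Gamma$ with axis $e$, whose aperture depends only on $n$ and
$m$. A ray that starts in $\Omega\cap Q^*$ in a direction of $\Gamma$ therefore
stays in $\Omega$ as long as it stays in $Q^*$. It follows that
\[
  D=(\Omega\cap Q^*)+\Gamma\qquad\text{satisfies}\qquad D\cap Q^*=\Omega\cap Q^* .
\]
The set $D$ is a union of translates of $\Gamma$ with vertices in a bounded set. So
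it is the region above the graph, in the direction $e$, of a function with
Lipschitz constant at most $C$.

By Stein's theorem \cite[Chapter VI, \S3]{St}, there is a linear extension operator
$S$ that maps $W^{k,\infty}(D)$ to $W^{k,\infty}(\R^{n+1})$ for every $k\geq0$, with
norm depending only on $n$, $k$ and this Lipschitz constant. Fix
$\zeta\in C_c^\infty(Q^*)$ equal to $1$ on $Q$. We extend $\zeta u$ by zero to $D$
and set $E_ju=S(\zeta u)|_Q$. \qed

\subsection{Extension of the initial pressure}

\begin{lemma}\label{lem:whitney}
Let $w\geq0$ be continuous with compact support, and let
$U=\{w>0\}\neq\emptyset$. Assume that $w\in C^1(U)$ and that $\nabla w$ is Lipschitz
on $U$ with constant $L$. Then $w|_U$ has an extension $f$ to $\R^n$ with
$\Lip(\nabla f)\leq CL$. If $w$ is smooth up to the boundary on $U$, then $f$ can be
chosen in $C^\infty(\R^n)$.
\end{lemma}

\begin{proof}
We extend $\nabla w$ to $\ovl U$ by continuity. Let $x\neq y$ be points of $U$, and
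write $y=x+de$ with $|e|=1$ and $d>0$. We claim that
\begin{equation}\label{eq:whitney}
  |w(y)-w(x)-\nabla w(x)\cdot(y-x)|\leq4Ld^2 .
\end{equation}
This is clear if the segment $[x,y]$ lies in $U$. Otherwise let $z$ and $z'$ be the
first and the last zero of $w$ on it. Then
$\nabla w(z)\cdot e\leq0\leq\nabla w(z')\cdot e$, and these two numbers differ by at
most $Ld$. Hence $|\nabla w\cdot e|\leq2Ld$ on $[x,y]\cap\ovl U$. It follows that
$w(x)$ and $w(y)$ lie in $[0,2Ld^2]$, which gives \eqref{eq:whitney}. By continuity
\eqref{eq:whitney} holds on $\ovl U$.

By scaling we may assume that $L=1$ and that $U$ has diameter $1$. Since $\nabla w$
vanishes at a maximum point of $w$, both $w$ and $|\nabla w|$ are then at most $1$.
Whitney's extension theorem for $C^{1,1}$ jets \cite[Chapter VI, \S2]{St} now
provides $f$.

Suppose that $g\in C^\infty(\R^n)$ also extends $w|_U$. On $\ovl U$, the function
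$g-f$ and its gradient vanish, and $|D^2g|\leq L$. If $\eps$ is small, we thus have
\[
  |D^2g|\leq2L,\qquad|\nabla(g-f)|\leq CL\eps,\qquad|g-f|\leq CL\eps^2
\]
within distance $\eps$ of $\ovl U$. Let $f_\eps$ be the convolution of $f$ with an
even mollifier of scale $\eps$. It satisfies the same three bounds as $g$, up to
constants, on all of $\R^n$. Choose a smooth $\psi$ equal to $1$ on $\ovl U$,
supported within distance $\eps$ of $\ovl U$, with
$|\partial_x^\alpha\psi|\leq C_\alpha\eps^{-|\alpha|}$. Then
$\psi g+(1-\psi)f_\eps$ is a smooth extension whose Hessian is bounded by $CL$.
\end{proof}

\end{document}
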